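\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{conjecture}{section}

\begin{document}
\title{Non-uniqueness of conformal welding for non-removable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Jordan curve is determined by its conformal welding, up to M\"obius transformations, if and only if it is conformally removable, and that the normalized solutions of a solvable welding problem always form a contractible space. Both facts come from one contraction of the group of normalized homeomorphisms of the sphere, along which each map stays conformal wherever it was conformal to begin with. The same contraction shows that being a conformal welding is a local property of a circle homeomorphism.
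\end{abstract}
\maketitle

\section{Introduction}

A conformally removable Jordan curve is determined by its conformal welding, up to a M\"obius transformation. The converse looks like a tautology, but it is not one: Younsi \cite{You18} constructed a curve that is mapped \textit{onto itself} by a non-M\"obius homeomorphism of the sphere, conformal off the curve. Whether the converse holds is an open problem; see \cite{You18} and Bishop \cite{Bis26}. It is known for the flexible curves of Bishop \cite{Bis94,Bis07}, whose weldings are shared by curves of every Hausdorff dimension in $[1,2]$, as Rodriguez \cite{Rod26} has shown. We prove the converse for all curves, and we find the homotopy type of the set of solutions.

\begin{theorem}\label{theorem:welding}
Let $\Gamma\subset\Ch$ be a Jordan curve with conformal welding $h$.
\begin{enumerate}[\upshape(i)]
\item Every curve with welding $h$ is a M\"obius image of $\Gamma$ if and only if $\Gamma$ is conformally removable. If $\Gamma$ is not removable, then uncountably many curves have welding $h$, no two of which are M\"obius images of each other.
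\item The space of normalized solutions of the welding problem for $h$ is contractible.
\end{enumerate}
\end{theorem}

In particular, two curves with the same welding can be deformed into each other through curves with that welding. Behind Theorem \ref{theorem:welding} lies a statement about arbitrary compact sets. Let $\HH$ be the group of orientation-preserving homeomorphisms of $\Ch$ that fix $0,1,\infty$, with the topology of uniform convergence. For a compact set $K\subset\Ch$, let $\CH(K)$ consist of those $F\in\HH$ that are conformal in $\Ch\setminus K$.

\begin{theorem}\label{theorem:CH}
For every compact set $K\subset \Ch$ the space $\CH(K)$ is contractible. It is either a single point, or it contains a homeomorphic copy of $[0,1]^m$ for every $m$.
\end{theorem}

For $K=\Ch$ the first assertion is Kneser's theorem \cite{Kne26}. A quasiconformal element of $\CH(K)$ can be joined to the identity by scaling its Beltrami coefficient, as in Earle--Eells \cite{EE69}. However, if $K$ has area zero, then the identity is the only such element, and we know of no earlier result that provides even one non-constant path in $\CH(K)$ for a general non-removable $K$. We expect more to be true, but we do not prove it.

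\begin{conjecture}
If $K$ is not removable, then $\CH(K)$ is homeomorphic to the Hilbert space $\ell^2$.
\end{conjecture}

Let us fix the terminology used above. Conformal maps are injective and meromorphic. We write $\D$ for the unit disk, $\T=\partial\D$, and $\D^*=\Ch\setminus\overline\D$.

\begin{definition}
A compact set $K$ is \textit{(conformally) removable} if $\CH(K)=\{\id\}$.

Let $h$ be an orientation-preserving homeomorphism of $\T$. A \textit{solution} of the welding problem for $h$ is a pair $(f,g)$ of conformal maps from $\D$ and $\D^*$ onto the two complementary components of a Jordan curve $\Gamma$, whose homeomorphic extensions to $\T$ satisfy $f=g\circ h$. In this case $h$ is a \textit{conformal welding} and $\Gamma$ \textit{has welding} $h$. The solution is \textit{normalized} if $f$ maps $1,i,-1$ to $0,1,\infty$. Solutions are given the topology of uniform convergence.
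\end{definition}

We can now state the main result of the paper.

\begin{theorem}\label{theorem:main}
There is a continuous map $\HH\times[0,\infty]\to\HH$, $(F,r)\mapsto F_r$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item\label{item:ends} $F_0=\id$ and $F_\infty=F$.
\item\label{item:conformal} $F_r$ is conformal in every open set in which $F$ is conformal.
\item\label{item:local} If $0<r<\infty$, then $F_r$ is conformal in $\{z\in\Ch:|z|>4r\}$, and $F_r\circ F^{-1}$ is conformal in a neighborhood of $0$.
\end{enumerate}
\end{theorem}

By \ref{item:ends} and \ref{item:conformal}, this one homotopy contracts all the spaces $\CH(K)$ at once. Property \ref{item:local} allows us to isolate the behavior of $F$ near a point. In particular, it implies that removability is a local property. That fact is not new: Ntalampekos \cite{Nta26} has recently proved it, together with the equivalence of conformal removability, removability for continuous $W^{1,2}$ functions, and the CNED condition. We do not use these results. Combined with Theorem \ref{theorem:welding}, they show that each of the last two conditions also characterizes the curves that are determined by their welding.

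The proof of Theorem \ref{theorem:main} bears some resemblance to the method by which Ntalampekos \cite{Nta21}, building on Whyburn \cite{Why58}, showed that all Sierpi\'nski carpets are non-removable. There, a subdivision into cells is drawn on an auxiliary sphere and pulled back, conformal maps are prescribed on some of the pieces independently of each other, and one passes to a limit while controlling both the maps and their inverses. Independent prescriptions are possible because the cuts are free to move. Our construction has a similar freedom, with no carpet to make room for it. Our subdivision of the auxiliary sphere has two cells, separated by a round circle, and the map that pulls it back is the unknown. On one cell we prescribe the standard conformal structure, and on the other the structure induced by $F$. No regularity of $F$ is needed for this problem to have a solution, and the solution turns out to be unique (Lemma \ref{lemma:rigidity}). Continuity follows from uniqueness.

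Our tools are classical. Solving a Beltrami equation whose coefficient depends on the solution by a fixed point theorem is a standard device \cite[Chapter 8]{AIM09}. Equicontinuity comes from the length--area method, and the proof of uniqueness is in the spirit of Kato's inequality \cite{Kat72}.

Theorem \ref{theorem:main} also has a consequence for the existence of weldings. Glue $\overline\D$ to $\overline{\D^*}$ by identifying $\zeta\in\T$ with $h(\zeta)$. The result is a topological sphere $X_h$ that contains a Jordan curve $J$, and $X_h\setminus J=\D\sqcup\D^*$ has a complex structure. Call a homeomorphism from an open subset of $X_h$ onto an open subset of $\C$ a \textit{chart} if it is conformal off $J$. When $J$ is removable in the charts, any two of them are holomorphically compatible. In general they are not, but they can be corrected.

\begin{prop}\label{prop:local}
If every point of $J$ lies in the domain of a chart, then $h$ is a conformal welding.
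\end{prop}

\section{Proof of Theorem \ref{theorem:main}}

Distances, lengths, and areas in this section refer to the spherical metric. For $\rho\in[0,\infty]$ we set
\[
D_\rho=\{w\in\Ch:|w|<\rho\}\qquad\text{and}\qquad D_\rho^*=\{w\in\Ch:|w|>\rho\},
\]
where $|\infty|=\infty$. Recall that inversion is continuous in $\HH$.

\begin{definition}\label{definition:splitting}
A \textit{splitting} of $F\in\HH$ is a pair $(G,\rho)\in\HH\times[0,\infty]$ such that
\begin{enumerate}[(1)]
\item $G^{-1}$ is conformal in $D_\rho^*$, and
\item $F\circ G^{-1}$ is conformal in $D_\rho$.
\end{enumerate}
If $0<\rho<\infty$ and $G^{-1}(w)=cw+O(1)$ as $w\to\infty$, then the \textit{size} of the splitting is $\rho|c|$. If $\rho\in\{0,\infty\}$, then the size is $\rho$.
\end{definition}

Since points are removable, $(\id,0)$ is the only splitting of size $0$ and $(F,\infty)$ is the only splitting of size $\infty$.

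The values omitted by a conformal map $\zeta+b+O(1/\zeta)$ of $\D^*$ lie within Euclidean distance $2$ of $b$ \cite[Chapter 1]{Pom92}. Hence, if $0<\rho<\infty$ and $P$ is a homeomorphism of $\Ch$ that fixes $0$ and $\infty$, is conformal in $D_\rho^*$, and satisfies $P(w)=cw+O(1)$, then
\begin{equation}\label{eq:koebe}
|P(w)|\le 4\rho|c|\qquad\text{for } |w|\le\rho.
\end{equation}

We will see that $F$ has exactly one splitting of each size. Uniqueness rests on the next lemma, whose proof is postponed to Section \ref{section:rigidity}. Note that nothing is assumed about $T$ at the points that it carries across the unit circle.

\begin{lemma}\label{lemma:rigidity}
Let $T$ be a homeomorphism of $\Ch$ that fixes $0$ and $\infty$ and is conformal in the open sets
\[
V^+=\D^*\cap T^{-1}(\D^*)\qquad\text{and}\qquad V^-=\D\cap T^{-1}(\D).
\]
If $T(z)/z\to1$ as $z\to\infty$, then $T=\id$.
\end{lemma}

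Existence and continuity both depend on the following compactness property.

\begin{lemma}\label{lemma:compact}
Suppose that $F^n\to F$ in $\HH$ and that $(G_n,\rho_n)$ is a splitting of $F^n$ of size $r_n$. Then, along a subsequence, $(G_n,\rho_n)$ converges to a splitting $(G,\rho)$ of $F$ and $r_n$ converges to its size.
\end{lemma}

\begin{proof}
We first show that the maps $P_n=G_n^{-1}$ are equicontinuous. Let $\omega$ be a common non-decreasing modulus of continuity of the maps $(F^n)^{-1}$. Let $\lambda_n$ be the norm of the derivative of $P_n$ in $D^*_{\rho_n}$, and of $F^n\circ P_n$ in $D_{\rho_n}$. Both maps are injective, so $\int\lambda_n^2\,dA\le8\pi$.

Fix $w_0\in\Ch$ and a small $\delta>0$. Let $C_s$ be the circle of radius $s$ centered at $w_0$, and let $L(s)$ be the integral of $\lambda_n$ over $C_s\cap(D_{\rho_n}\cup D_{\rho_n}^*)$. By the Cauchy--Schwarz inequality,
\[
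\int_\delta^{\sqrt\delta}\frac{L(s)^2}{s}\,ds\le 2\pi\int\lambda_n^2\,dA\le16\pi^2 .
\]
Thus there is $s\in(\delta,\sqrt\delta)$ such that $C_s\neq\{|w|=\rho_n\}$ and
\[
L(s)\le\ell\coloneqq 20\,(\log(1/\delta))^{-1/2}.
\]
The sets $C_s\cap D_{\rho_n}^*$ and $C_s\cap D_{\rho_n}$ are connected, and their closures cover $C_s$. The image of the first under $P_n$ has diameter at most $\ell$. The image of the second under $F^n\circ P_n$ has diameter at most $\ell$. Therefore
\[
\diam P_n(C_s)\le \ell+\omega(\ell),
\]
and $P_n(C_s)$ lies in a closed ball $B$ of radius $\ell+\omega(\ell)$. If $\delta$ is small, then $B$ and the ball $B(w_0,s)$ each contain at most one of the points $0,1,\infty$, which are fixed by $P_n$. The connected set $\Ch\setminus B$ lies on one side of the Jordan curve $P_n(C_s)$ and contains two of these points, so that side is not $P_n(B(w_0,s))$. Hence $P_n(B(w_0,\delta))\subset B$, which proves equicontinuity.

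Pass to a subsequence so that $\rho_n\to\rho$ and $P_n\to P$ uniformly. Then $P$ is surjective and fixes $0,1,\infty$. By Hurwitz's theorem, each of the maps $P|_{D_\rho^*}$ and $F\circ P|_{D_\rho}$ is conformal or constant.

If $\rho=0$, it follows that $P=\id$. The leading coefficients of $P_n$ at $\infty$ tend to $1$, so $r_n\to0$. If $\rho=\infty$, it follows that $F\circ P=\id$. By \eqref{eq:koebe} we have $\liminf 4r_n\ge|F^{-1}(w)|$ for every $w\in\C$, so $r_n\to\infty$. This settles these two cases.

Suppose that $0<\rho<\infty$. If $P$ were constant on an arc of $\partial D_\rho$, then both $P|_{D_\rho^*}$ and $F\circ P|_{D_\rho}$ would be constant, by the reflection principle, and so would $P$. Hence $P$ is not constant on any such arc. In particular, both maps are conformal.

Next, every fiber $P^{-1}(z)$ is connected. Indeed, if $\varepsilon_n$ is the uniform distance between $P_n$ and $P$, then the connected sets $P_n^{-1}(\overline B(z,\varepsilon_n))$ contain $P^{-1}(z)$ and converge to it in the Hausdorff sense. A point of the fiber that is not on $\partial D_\rho$ is isolated in the fiber, so it is the whole fiber. Otherwise the fiber is a connected subset of $\partial D_\rho$ that contains no arc. In both cases it is a single point. Thus $P\in\HH$, the pair $(P^{-1},\rho)$ is a splitting of $F$, and $G_n\to P^{-1}$. The leading coefficients at $\infty$ converge, and hence so do the sizes.
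\end{proof}

\begin{lemma}\label{lemma:existence}
Every $F\in\HH$ has a splitting of each size $r\in(0,\infty)$.
\end{lemma}

\begin{proof}
Every homeomorphism of the sphere is a uniform limit of smooth diffeomorphisms \cite{Mun60}. After post-composing these with M\"obius transformations, we see that diffeomorphisms are dense in $\HH$. By Lemma \ref{lemma:compact}, we may therefore assume that $F$ is a diffeomorphism. Let $\mu$ be its Beltrami coefficient, $k=\|\mu\|_\infty<1$, and $Q=\{|z|\le4r\}$.

We use the measurable Riemann mapping theorem in the following form \cite[Chapter 5]{AIM09}. If $\nu$ is measurable, $|\nu|\le k$, and $\nu=0$ outside $Q$, then there is a unique quasiconformal homeomorphism $g^\nu$ of $\C$ with Beltrami coefficient $\nu$ such that $g^\nu(0)=0$ and $g^\nu(z)=z+O(1)$ at $\infty$. These maps form a compact family for locally uniform convergence, and $g^{\nu_j}\to g^\nu$ whenever $\nu_j\to\nu$ almost everywhere.

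For an integer $j>1/r$, let $\chi_j\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,r-1/j]$, and equal to $0$ on $[r,\infty)$. For $\varphi\in C(Q,\C)$ let $\nu(\varphi)=\chi_j(|\varphi|)\,\mu$ on $Q$ and $\nu(\varphi)=0$ elsewhere. The map $\varphi\mapsto g^{\nu(\varphi)}|_Q$ is continuous on $C(Q,\C)$ and has relatively compact image. By Schauder's theorem it has a fixed point. We obtain a map $g_j$ in the above family whose Beltrami coefficient is $\chi_j(|g_j|)\,\mu$ on $Q$ and $0$ elsewhere.

This coefficient vanishes where $|g_j|>r$, so $g_j^{-1}$ is conformal in $D_r^*$. By \eqref{eq:koebe}, $g_j^{-1}(D_r)\subset Q$. Hence $g_j$ and $F$ have the same Beltrami coefficient on $g_j^{-1}(D_{r-1/j})$, and $F\circ g_j^{-1}$ is conformal in $D_{r-1/j}$. A subsequence of $g_j$ converges to a map $g$ in the family. Then $g^{-1}$ is conformal in $D_r^*$, $F\circ g^{-1}$ is conformal in $D_r$, and $g^{-1}(w)=w+O(1)$. The pair $(g/g(1),\,r/|g(1)|)$ is a splitting of $F$ of size $r$.
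\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $(G_1,\rho_1)$ and $(G_2,\rho_2)$ be splittings of $F$ of the same size $r\in(0,\infty)$, with $G_i^{-1}(w)=c_iw+O(1)$. Set $\widetilde G_i=c_iG_i/r$. Then $\widetilde G_i^{-1}$ is conformal in $\D^*$, $F\circ\widetilde G_i^{-1}$ is conformal in $\D$, and $\widetilde G_i^{-1}(w)=rw+O(1)$. Consider the homeomorphism
\[
T=\widetilde G_2\circ\widetilde G_1^{-1}=(F\circ\widetilde G_2^{-1})^{-1}\circ(F\circ\widetilde G_1^{-1}).
\]
The first expression shows that $T$ is conformal in $\D^*\cap T^{-1}(\D^*)$ and that $T(z)/z\to1$ at $\infty$. The second shows that $T$ is conformal in $\D\cap T^{-1}(\D)$. By Lemma \ref{lemma:rigidity}, $T=\id$. Since $G_1(1)=G_2(1)=1$, we obtain $G_1=G_2$ and then $\rho_1=\rho_2$.

Together with Lemma \ref{lemma:existence}, this shows that $F$ has exactly one splitting $(G,\rho)$ of each size $r\in[0,\infty]$. We define $F_r=G$. Property \ref{item:ends} is clear. By Lemma \ref{lemma:compact} and uniqueness, if $(F^n,r_n)\to(F,r)$, then every subsequence of $(F^n)_{r_n}$ has a further subsequence that converges to $F_r$. This proves continuity.

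To prove \ref{item:conformal}, suppose that $F$ is conformal in an open set $\Omega$ and that $0<r<\infty$. The map $G^{-1}$ is conformal in $G(\Omega)\cap D_\rho^*$. It is also conformal in $G(\Omega)\cap D_\rho$, because $G^{-1}=F^{-1}\circ(F\circ G^{-1})$. Since it is continuous across the round circle $\partial D_\rho$, Morera's theorem shows that it is conformal in $G(\Omega)$. Thus $G$ is conformal in $\Omega$.

Finally, $G$ is conformal in $G^{-1}(D_\rho^*)$, which contains $\{|z|>4r\}$ by \eqref{eq:koebe}. Also, $G\circ F^{-1}$ is conformal in $F(G^{-1}(D_\rho))$, which contains $0$. This is \ref{item:local}.
\end{proof}

\section{Proof of Theorems \ref{theorem:welding} and \ref{theorem:CH}}

\begin{proof}[Proof of Theorem \ref{theorem:CH}]
Contractibility follows from parts \ref{item:ends} and \ref{item:conformal} of Theorem \ref{theorem:main}. Suppose that there is $F\in\CH(K)$ with $F\neq\id$, and let $N\subset K$ be the complement of the largest open set in which $F$ is conformal. Finite sets are removable, so $N$ is infinite. Fix $m$, distinct points $x_1,\dots,x_m\in N\setminus\{0,1,\infty\}$, and pairwise disjoint closed disks $B_j$ centered at $x_j$ that avoid $0,1,\infty$. Let $B_j'$ be the concentric closed disk of half the radius, and let $K_j=K\cap B_j'$.

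We claim that $K_j$ is not removable. Choose M\"obius transformations $L,M$ such that $L(x_j)=0$ and $F'=M\circ F\circ L^{-1}\in\HH$. Choose $r>0$ so small that $L^{-1}(\{|z|\le4r\})\subset B_j'$. By parts \ref{item:conformal} and \ref{item:local}, the homeomorphism $F'_r\circ L$ is conformal off $K$ and off $B_j'$, and near $x_j$ it is the composition of $F$ with a conformal map. Hence it is conformal off $K_j$ but is not M\"obius. This proves the claim.

The metric space $\CH(K_j)$ is thus path-connected and has more than one point, so there is a continuous injection $a_j\colon[0,1]\to\CH(K_j)$. For $t\in[0,1]^m$ we define a complex structure on the sphere by using the identity as a coordinate on $\Ch\setminus\bigcup_jB_j'$ and $a_j(t_j)$ as a coordinate on $\inter B_j$. These coordinates are holomorphically compatible. Call the resulting Riemann surface $S_t$. By the uniformization theorem there is a unique biholomorphic map $\Phi_t\colon S_t\to\Ch$ that fixes $0,1,\infty$. It is conformal, in the usual sense, off $\bigcup_jK_j$. Hence $\Phi_t\in\CH(K)$.

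The map $t\mapsto\Phi_t$ is injective. Indeed, if $\Phi_t=\Phi_{t'}$, then $a_j(t_j')\circ a_j(t_j)^{-1}$ is conformal in $a_j(t_j)(\inter B_j)$, as well as off $a_j(t_j)(K_j)$. It is therefore the identity, and $t_j=t_j'$.

It remains to check continuity. Let $t^n\to t$. The coordinates of $S_{t^n}$ and their inverses converge uniformly to those of $S_t$. Every point has a neighborhood that misses two of the points $0,1,\infty$. In such a neighborhood, the maps $\Phi_{t^n}$, written in the coordinates of $S_{t^n}$, are conformal and omit two fixed values. Such maps form a normal family \cite[Chapter II, \S5]{LV73}. So every subsequence of $\Phi_{t^n}$ has a further subsequence that converges uniformly to a holomorphic map $S_t\to\Ch$. The limit fixes $0,1,\infty$ and has degree one, so it equals $\Phi_t$. Hence $t\mapsto\Phi_t$ is an embedding of $[0,1]^m$ in $\CH(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:welding}]
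After applying a M\"obius transformation, we may assume that $\Gamma$ is the curve of a normalized solution $(f,g)$. If $F\in\CH(\Gamma)$, then $(F\circ f,F\circ g)$ is a normalized solution. Conversely, if $(f_1,g_1)$ is a normalized solution, then $f_1\circ f^{-1}$ and $g_1\circ g^{-1}$ agree on $\Gamma$ and define an element of $\CH(\Gamma)$. This correspondence is a homeomorphism, so (ii) follows from Theorem \ref{theorem:CH}. It also shows that the curves with welding $h$ are exactly the M\"obius images of the curves $F(\Gamma)$, $F\in\CH(\Gamma)$. If $\Gamma$ is removable, these are the M\"obius images of $\Gamma$.

Now let $\Gamma$ be non-removable. Suppose, for a contradiction, that there is a countable family of Jordan curves such that each $F(\Gamma)$, $F\in\CH(\Gamma)$, is a M\"obius image of one of them. Choose conformal maps $\varphi_1,\varphi_2,\dots$ from $\D$ onto all the complementary components of the curves in this family. Then for each $F\in\CH(\Gamma)$ we can write
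\begin{equation}\label{eq:finite}
F\circ f=M\circ\varphi_k\circ A
\end{equation}
for some $k$, some M\"obius transformation $M$, and some automorphism $A$ of $\D$.

Let $Y$ be the space of continuous maps from $\{|z|\le1/2\}$ to $\Ch$, with the uniform spherical metric. Let $Z\subset Y$ be the set of restrictions of the maps $F\circ f$, $F\in\CH(\Gamma)$. For each $k$, the right-hand side of \eqref{eq:finite} defines a locally Lipschitz map into $Y$ from the $9$-dimensional Lie group of pairs $(M,A)$. Hence $Z$ has Hausdorff dimension at most $9$.

On the other hand, the natural map $\CH(\Gamma)\to Z$ is continuous and injective. To see the latter, suppose that $F\circ f=\widetilde F\circ f$ on $\{|z|\le 1/2\}$. Then $F=\widetilde F$ on $f(\overline\D)$. Thus $g^{-1}\circ\widetilde F^{-1}\circ F\circ g$ is a conformal automorphism of $\D^*$ that fixes $\T$ pointwise, and $F=\widetilde F$ everywhere. By Theorem \ref{theorem:CH}, $Z$ contains a homeomorphic copy of $[0,1]^{10}$. The Hausdorff dimension of a separable metric space is at least its topological dimension \cite[Chapter VII]{HW41}, so we have reached a contradiction. This proves (i).
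\end{proof}

\section{Proof of Proposition \ref{prop:local}}

We say that two charts are \textit{compatible at} a point $x$ if their transition map is conformal near the image of $x$. This is automatic when $x\notin J$.

Let $\varphi\colon U\to\C$ and $\psi$ be charts defined at a point $x\in J$, and let $W$ be a neighborhood of $x$. We claim that there is a chart $\widetilde\varphi\colon U\to\C$ that is compatible with $\psi$ at $x$, and with $\varphi$ at all points of $U\setminus W$.

We may assume that $\varphi(x)=0$. Take a closed disk $B$ centered at $0$ such that $B\subset\varphi(U\cap W)$ and $\psi\circ\varphi^{-1}$ is defined on $B$. By the Schoenflies theorem, $\psi\circ\varphi^{-1}|_B$ extends to a homeomorphism of $\Ch$. It preserves orientation, since it is conformal in an open set. After post-composing with a M\"obius transformation we obtain a map $F\in\HH$, conformal in $\inter B\setminus\varphi(J\cap U)$. Choose $r>0$ with $\{|z|\le4r\}\subset\inter B$ and set $\widetilde\varphi=F_r\circ\varphi$. By parts \ref{item:conformal} and \ref{item:local} of Theorem \ref{theorem:main}, $F_r$ is conformal in $\inter B\setminus\varphi(J\cap U)$ and in $\{|z|>4r\}$. Hence $\widetilde\varphi$ is a chart, and it is compatible with $\varphi$ outside $W$. Since $F_r\circ F^{-1}$ is conformal near $0$, it is compatible with $\psi$ at $x$. The claim follows.

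Now divide $J$, by cyclically ordered points $x_1,\dots,x_n$ with $n\ge3$, into closed arcs $J_i=[x_i,x_{i+1}]$, each contained in the domain of a chart $\varphi_i$. Indices are taken modulo $n$. By the claim, there is a chart $\widetilde\varphi_i$ with the same domain that is compatible with $\varphi_i$ at $x_i$ and with $\varphi_{i+1}$ at $x_{i+1}$. Then $\widetilde\varphi_i$ and $\widetilde\varphi_{i+1}$ are compatible at $x_{i+1}$, and hence at all nearby points.

Delete from the domain of $\widetilde\varphi_i$ the part of $J$ that lies outside an open arc slightly larger than $J_i$. If these arcs are close enough to the arcs $J_i$, then the restricted charts are compatible wherever they overlap. Together with the complex structure of $X_h\setminus J$, they turn $X_h$ into a Riemann surface. The uniformization theorem gives a homeomorphism $X_h\to\Ch$ that is conformal off $J$. Its restrictions to $\D$ and $\D^*$ solve the welding problem for $h$.\qed

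\section{Proof of Lemma \ref{lemma:rigidity}}\label{section:rigidity}

We compare two arc lengths: that of the part of $\T$ which $T$ moves inwards, and that of the part which $T^{-1}$ moves outwards. Set
\[
A=\{\theta\in\mathbb R/2\pi\mathbb Z:|T(e^{i\theta})|<1\},\qquad
B=\{\theta\in\mathbb R/2\pi\mathbb Z:|T^{-1}(e^{i\theta})|>1\},
\]
and let $|A|,|B|$ be their Lebesgue measures. Let $E=\{1<|z|<\infty\}$. The function $\log|z/T(z)|$ is harmonic in $V^+$, including at $\infty$. Its positive part is subharmonic, so
\[
\nu=\Delta\log^+|z/T(z)|
\]
is a positive measure on $V^+\cap E$. We first prove that
\begin{equation}\label{eq:flux}
|A|+\nu(V^+\cap E)\le|B|.
\end{equation}
For this we use only that $T$ is a homeomorphism which fixes $\infty$ and is conformal in $V^+$.

Consider the continuous function $v=\log^+|T|$ on $E$. For $\varepsilon>0$ let $v_\varepsilon=\max\{v,\varepsilon\}$. This function is locally constant near the points of $E\setminus V^+$. In $V^+\cap E$ it is the composition of the conformal map $T$ with $\max\{\log|w|,\varepsilon\}$, whose Laplacian is the measure $d\theta$ on the circle $w=e^{\varepsilon+i\theta}$. Hence, for $\chi\in C_c^\infty(E)$, extended by zero,
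\[
\int v_\varepsilon\,\Delta\chi\,dx\,dy=\int_0^{2\pi}\chi\bigl(T^{-1}(e^{\varepsilon+i\theta})\bigr)\,d\theta .
\]
Letting $\varepsilon\to0$, we see that $\mu=\Delta v$ is a positive measure on $E$. It is carried by the set $\{|T|=1\}$, and its total mass is $|B|$.

Next, define $u=\max\{\log|z|-v,\,0\}$ on $E$. In $V^+\cap E$ we have $u=\log^+|z/T(z)|$ and $\mu=0$. Near a point of $E\setminus V^+$ we have $v<\log|z|$, so $u=\log|z|-v$ and $\Delta u=-\mu$ there. These two open sets cover $E$, and on their overlap both $\mu$ and $\nu$ vanish. Extending $\nu$ by zero, we conclude that
\[
\Delta u=\nu-\mu\qquad\text{in } E.
\]

For $s>0$ let $m(s)=\int_0^{2\pi}u(e^{s+i\theta})\,d\theta$. The distribution $m''$ is the push-forward of $\nu-\mu$ under $z\mapsto\log|z|$. In particular, $m$ is locally absolutely continuous. For large $s$ it is convex and bounded, so $m'(s)\to0$ as $s\to\infty$. Therefore
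\[
m'(s)=\mu(\{|z|>e^s\})-\nu(\{|z|>e^s\})\qquad\text{for a.e.\ } s>0 .
\]
Since $0\le u\le\log|z|$, we have $m(s)\to0$ as $s\to0$. It follows that
\[
\frac{m(s)}{s}\le|B|-\nu(\{|z|>e^{s_0}\})\qquad\text{whenever } 0<s<s_0 .
\]
On the other hand, if $\theta\in A$, then $u(e^{s+i\theta})=s$ for all small $s>0$. By Fatou's lemma, $\liminf_{s\to0}m(s)/s\ge|A|$. Letting $s_0\to0$ gives \eqref{eq:flux}.

Now we use the conformality of $T$ in $V^-$. The homeomorphism
\[
\widetilde T(z)=1/T^{-1}(1/z)
\]
fixes $\infty$ and is conformal in $\D^*\cap\widetilde T^{-1}(\D^*)$, which is the image of $T(V^-)$ under $z\mapsto1/z$. The sets that play the roles of $A$ and $B$ for $\widetilde T$ are $-B$ and $-A$, respectively. Applying \eqref{eq:flux} to $\widetilde T$ gives $|B|\le|A|$. Comparing this with \eqref{eq:flux} for $T$, we obtain $\nu=0$.

Thus $\log^+|z/T(z)|$ is harmonic in a neighborhood of $\infty$, the singularity at $\infty$ being removable. It is non-negative and vanishes at $\infty$, so it vanishes identically there. The harmonic function $\log|z/T(z)|$ therefore has a local maximum at $\infty$ and is constant near $\infty$. Hence $T=\id$ in the component $V$ of $V^+$ that contains $\infty$. If $z\in\D^*$ is a limit point of $V$, then $T(z)=z$, so $z\in V^+$ and $z\in V$. It follows that $V=\D^*$.

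Consequently $T$ fixes $\overline{\D^*}$ pointwise and $V^-=\D$. So $T$ is holomorphic in $\D$ and equals the identity on $\T$, which gives $T=\id$.\qed

\end{document}
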